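\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}[Lem]{Proposition}
\newtheorem{Cor}[Lem]{Corollary}
\newtheorem{Thm}[Lem]{Theorem}
\theoremstyle{remark}
\newtheorem{Rem}[Lem]{Remark}
\newcommand\ot{\otimes}
\newcommand\CC{\mathbb C}
\newcommand\ZZ{\mathbb Z}
\newcommand\one{\mathbf 1}
\newcommand\cA{\mathcal A}
\newcommand\cP{\mathcal P}
\newcommand\cB{\mathfrak B}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\HC{HC}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\gr{gr}
\DeclareMathOperator\id{id}
\begin{document}
\title{Hilbert series and prime divisors of finite graded quasi-Hopf algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{16T05, 16E40, 18M20}
\keywords{Quasi-Hopf algebra, Nichols algebra, Frobenius--Schur indicator}
\begin{abstract}
Let $H$ be a finite-dimensional complex quasi-Hopf algebra whose Jacobson
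radical $J$ is a quasi-Hopf ideal. We show that the Hilbert series of the
$J$-adic filtration is $\dim(H/J)$ times a product of cyclotomic
polynomials, and that every prime divisor of $\dim H$ divides $\dim(H/J)$.
In particular, every finite-dimensional Nichols algebra over a finite group
$G$ has a cyclotomic Hilbert series, and every prime dividing its dimension
divides $|G|$. We also obtain a test, in degrees two and three, for a
Nichols algebra to be infinite-dimensional.
\end{abstract}
\maketitle

\section{Introduction}

Let $H$ be a finite-dimensional quasibialgebra. Schauenburg \cite{Sch} proved
that $H$ has a quasiantipode if and only if the structure theorem for Hopf
modules of Hausser and Nill \cite{HN} holds over $H$. At the end of his paper
he isolates the part of that theorem which is needed to show that $H$ is
Frobenius: the tensor product of any module with the regular module is free,
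by an isomorphism natural in the module. We shall use this naturality to
solve two problems on the size of a graded quasi-Hopf algebra.

The first problem concerns the Hilbert series. Graded Hopf algebras occur in
the classification of pointed Hopf algebras as bosonizations of Nichols
algebras, and every known finite-dimensional Nichols algebra over a group has
a Hilbert series that is a product of cyclotomic polynomials \cite{FK,GHV}.
Lentner and Lochmann \cite{LL} observed the same for the graded traces of
group elements, and proved it for diagonal braidings and their foldings. For
an abelian group the explanation is Kharchenko's PBW basis \cite{Kha}. For
nonabelian groups one can read off the factorization in those cases where a
classification is available \cite{HV,HMV,AHV}. The difficulty is that a simple
Yetter--Drinfeld module over a general group offers neither a PBW basis nor a
useful root system. Nor is the factorization a formal consequence of the
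axioms: Gurevich \cite{Gur} found braided exterior algebras with Hilbert
series $1+dt+t^2$ for $d>2$. We prove in Theorem~\ref{cyc} that the
factorization holds for every finite-dimensional graded quasi-Hopf algebra
with semisimple degree zero part, and for all its graded characters. One
consequence is that $\dim H\le 2^N\dim(H/J)$ if the radical $J$ is a quasi-Hopf
ideal with $J^{N+1}=0$.

The second problem is Cauchy's theorem. For a semisimple Hopf algebra,
Kashina, Sommerh\"auser and Zhu \cite{KSZ} showed that each prime dividing the
dimension divides the exponent. Ng and Schauenburg \cite{NS2} extended this to
semisimple quasi-Hopf algebras. These results say nothing about the primes
that might be contributed by the radical. We prove in Theorem~\ref{cauchy} and
Corollary~\ref{pointed} that a radical which is a quasi-Hopf ideal contributes
no new primes. Thus the dimension of a finite-dimensional pointed Hopf algebra
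has the same prime divisors as the order of its group of grouplike elements.
To our knowledge, both this and the cyclotomic factorization were open
already for Nichols algebras over finite groups.

Both theorems come from one identity. Natural freeness forces a direct summand
of the cyclic homology of $H$ to vanish, and the Euler characteristic of that
summand is a sum of higher Frobenius--Schur indicators. The method has several
precedents. Lorenz \cite{Lor} studied Hopf algebras through traces of
projective modules, which is cyclic homology in degree zero. Igusa \cite{Igu}
expressed the Euler characteristic of the cyclic homology of a graded algebra
through its Cartan determinant, and Bergh and Madsen \cite{BM} used his formula
to prove nonvanishing results. Our computation is an equivariant version of
Igusa's.

In Section~\ref{sec:nichols} we apply the vanishing theorem to Nichols
algebras directly, and find that finite dimension bounds the size of certain
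Hurwitz orbits by $12$.

Throughout, the base field is $\CC$, and modules are finite-dimensional left
modules.

\section{Freeness and cyclic homology}\label{sec:hc}

In this section and the next two, $H=\bigoplus_{j\ge0}H_j$ is a
finite-dimensional graded quasi-Hopf algebra. This means that all structure
maps preserve the grading, and that the associator and the two elements
belonging to the quasiantipode have degree zero. We assume that $A:=H_0$ is
semisimple. It is both a quasi-Hopf subalgebra and a quotient of $H$, and we
regard $A$-modules as $H$-modules. We suppress associativity isomorphisms.

We need the following fact from the end of \cite[Sec.~4]{Sch}. If $|V|$
denotes the vector space underlying an $H$-module $V$, there is an isomorphism
of $H$-modules
\begin{equation}\label{free}
 V\ot H\cong |V|\ot H,\qquad\text{natural in }V,
\end{equation}
where $H$ acts diagonally on the left hand side, and only on $H$ on the right
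hand side. The statement in \cite{Sch} is for right modules. It applies to
$H^{\mathrm{op}}$ because the antipode is bijective
(\cite{BC}, \cite[Thm.~4.1]{Sch}).

Let $\cA$ be the fusion category of $A$-modules, with unit $\one$. It has a
spherical structure for which the categorical dimension is the ordinary
dimension \cite[Sec.~8]{ENO}. Let $K$ be its complexified Grothendieck ring.
By \eqref{free} for $A$, the element
$$e=\frac{[A]}{\dim A}=\frac1{\dim A}\sum_{X\text{ simple}}\dim(X)[X]$$
is an idempotent satisfying $[X]e=\dim(X)e$. Applying the duality
anti-automorphism of $K$, which fixes $e$, we also get $e[X]=\dim(X)e$.

Put $P=H\ot_A\one$. This is a graded $H$-module, and we write $R_j\in\cA$ for
its component of degree $j$. Thus $R_0=\one$.

\begin{Lem}\label{proj}
For $Z\in\cA$ we have $P\ot Z\cong H\ot_AZ\cong Z\ot P$ as graded $H$-modules.
In particular, $[R_j]$ is central in $K$, and $\dim H_j=\dim R_j\cdot\dim A$.
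\end{Lem}
\begin{proof}
For a graded $H$-module $M$, duality gives isomorphisms of graded spaces
$$\Hom_H(P\ot Z,M)\cong\Hom_H(P,M\ot Z^*)\cong\Hom_A(\one,M\ot Z^*)
\cong\Hom_A(Z,M),$$
natural in $M$. The same argument with the other dual applies to $Z\ot P$. For
the last assertion take $Z=A$.
\end{proof}

Let $\cP$ be the category of the $H$-modules $P\ot Z$ with $Z\in\cA$. By the
Lemma it is equivalent to the category of projective $H$-modules, and its
morphism spaces are graded:
$$\Hom_H(P\ot Z,P\ot W)\cong\bigoplus_{j\ge0}\Hom_A(Z,R_j\ot W).$$
The morphisms of degree zero form a copy of $\cA$. For $X\in\cA$, the functor
$-\ot X$ on $\cP$ preserves degrees, and in this description it sends $f$ to
$f\ot X$.

We use two standard properties of the cyclic homology
$\HC_*(\cP)\cong\HC_*(H)$.

First, a linear functor $F$ induces a map $F_*$ that depends only on the
isomorphism class of $F$. If $0\to F'\to F\to F''\to0$ is a sequence of linear
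endofunctors of $\cP$ that is split exact on each object, then
$F_*=F'_*+F''_*$; see \cite{McC,Kel}.

Second, the grading of $\cP$ induces a grading on $\HC_*(\cP)$, which we call
the weight. The part of positive weight is computed by the reduced Connes
complex relative to the semisimple subcategory $\cA$; see \cite{Lod,Igu}. To
write it down, put $U=\bigoplus_{j>0}R_j$ and
$$D_k=\bigoplus_{Z_1,\dots,Z_k\text{ simple}}
\Hom_A(Z_1,U\ot Z_2)\ot\dots\ot\Hom_A(Z_k,U\ot Z_1).$$
Equivalently, $D_k$ is the coend of the same expression over all $Z_i\in\cA$.
If $\tau$ permutes the $k$ factors cyclically, the complex is
$$C_{k-1}=D_k/(1-(-1)^{k-1}\tau)D_k,\qquad k\ge1.$$
We shall not need the formula for its differential. The functors $-\ot X$ give
a right action of $K$ on $D_k$, which commutes with $\tau$ and induces an
action by chain maps on $C$.

\begin{Prop}\label{vanish}
The map $(-\ot H)_*$ is zero on the part of $\HC_*(\cP)$ of positive weight.
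The complex $Ce$ is exact.
\end{Prop}
\begin{proof}
The module $H$ has a filtration with quotients $H_j\in\cA$. For projective $Q$,
the induced filtration of $Q\ot H$ has projective quotients, so it splits.
Therefore $(-\ot H)_*=\sum_j(-\ot H_j)_*$. In particular this map preserves the
weight.

On the other hand, \eqref{free} says that $-\ot H$ factors through the category
of vector spaces, by way of the functor $V\mapsto V\ot H\cong P\ot(V\ot A)$.
This last functor takes values in morphisms of degree zero. So the image of
$(-\ot H)_*$ has weight zero, and the first assertion follows.

Finally, $Ce$ is a direct summand of $C$ on which $\sum_j[H_j]$ acts as the
nonzero scalar $\dim H$. Hence its homology vanishes.
\end{proof}

For $V\in\cA$, the pivotal structure gives a rotation operator $E$ on
$\Hom_A(\one,V^{\ot k})$, which moves the first tensor factor to the last
place. It satisfies $E^k=\id$, and on $\Hom_A(\one,V^{\ot ld})$ its $l$-th
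power is the rotation operator belonging to $V^{\ot l}$; see \cite{NS1}.

\begin{Lem}\label{slide}
There is a weight preserving isomorphism $D_ke\cong\Hom_A(\one,U^{\ot k})$
under which $\tau$ corresponds to $E$ or to $E^{-1}$.
\end{Lem}
\begin{proof}
Put $Y=U^{\ot k}$. Composing the $k$ morphisms identifies $D_k$ with
$$\int^{Z}\Hom_A(Z,Y\ot Z)=\bigoplus_{W\text{ simple}}\Hom_A(W,Y\ot W).$$
For $f\colon Z\to Y\ot Z$ let $\langle f\rangle$ be its class, and let
$\pi(f)\colon\one\to Y$ be its partial trace over $Z$. In diagrams, $\pi$ closes
the strands $Z_i$ to a circle with $k$ legs labelled $U$. Rotating the circle
shows that $\pi$ transforms $\tau$ into $E^{\pm1}$.

The map $\pi$ is onto, as one sees by taking $Z=\one$. Since
$\pi(f\ot X)=\dim(X)\pi(f)$, its restriction to $D_ke$ is still onto. It
remains to show that $\langle f\rangle e$ depends only on $\pi(f)$. This is the
usual handle slide.

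Let $W$ and $X$ be simple. Choose bases $a_i\colon W\to Z\ot X$ and
$b_i\colon Z\ot X\to W$ with $b_ia_j=\delta_{ij}\id_W$. The $W$-component of
$\langle f\ot X\rangle$ is $\sum_i(Y\ot b_i)(f\ot X)a_i$. By duality the bases
correspond to $\bar a_i\colon Z^*\ot W\to X$ and $\bar b_i\colon X\to Z^*\ot W$.
Comparing traces gives $\dim(X)\bar a_j\bar b_i=\delta_{ij}\dim(W)\id_X$, so
that
$$\sum_{X,i}\dim(X)\,\bar b_i\bar a_i=\dim(W)\id_{Z^*\ot W}.$$
Consequently the $W$-component of $\sum_X\dim(X)\langle f\ot X\rangle$ is
$\dim(W)\,\pi(f)\ot W$.
\end{proof}

\section{Indicators and the Hilbert series}

The $d$-th Frobenius--Schur indicator $\nu_d(V)$ of $V\in\cA$ is the trace of
$E$ on $\Hom_A(\one,V^{\ot d})$. We quote the following from Ng and Schauenburg
\cite{NS2}. The indicator is additive in $V$. There is an integer $n\ge1$, the
Frobenius--Schur exponent of $\cA$, such that $\nu_d(V)$ depends only on $d$
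modulo $n$, and $\nu_d(V)=\dim V$ if $n\mid d$. The numbers $n$ and $\dim A$ have
the same prime divisors.

Define
$$\psi_d(V)=\sum_{i\in(\ZZ/d)^\times}
\tr\bigl(E^i\mid\Hom_A(\one,V^{\ot d})\bigr).$$
Since $E^d=\id$, this is the sum of the images of $\nu_d(V)$ under the
automorphisms of the $d$-th cyclotomic field. So $\psi_d$ extends to a linear
form on $K$. Only finitely many numbers occur as indicators of simple objects.
Hence, writing $\varphi$ for Euler's function and fixing a norm on $K$, there
is a constant $c$ with
\begin{equation}\label{psi}
 |\psi_d(x)|\le c\,\varphi(d)\|x\|\ \text{ for all }d,\qquad
 \psi_d(x)=\varphi(d)\dim x\ \text{ if }n\mid d.
\end{equation}
Note that $\psi_1(V)=\dim\Hom_A(\one,V)$.

The polynomial $h(t)=\sum_j[R_j]t^j$ has constant term $1$ and central
coefficients. We define central elements $p_m\in K$ by
$$\log h(t)=\sum_{m\ge1}\frac{p_m}m\,t^m.$$

\begin{Prop}\label{identity}
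For every $a\ge1$ we have $\sum_{d\mid a}\psi_d(p_{a/d})=0$.
\end{Prop}
\begin{proof}
The part of $Ce$ of weight $a$ is a finite-dimensional exact complex by
Proposition~\ref{vanish}. Let $T(k,j)$ be the trace of $E^j$ on the part of
$\Hom_A(\one,U^{\ot k})$ of weight $a$. By Lemma~\ref{slide}, the vanishing of
the Euler characteristic reads
$$\sum_{k\ge1}\frac1k\sum_{j=1}^k(-1)^{(k-1)(j+1)}T(k,j)=0.$$
Write $l=\gcd(k,j)$, $k=ld$ and $j=li$. The sign is $-1$ exactly when $k$ and
$j$ are both even, so it equals $(-1)^{l-1}$.

Put $W=U^{\ot l}=\bigoplus_mW_m$. Then $E^j$ is the $i$-th power of the rotation
on $\Hom_A(\one,W^{\ot d})$. It permutes the summands
$\Hom_A(\one,W_{m_1}\ot\dots\ot W_{m_d})$. Since $i$ is prime to $d$, only those
with $m_1=\dots=m_d$ contribute to the trace. Thus the sum of the $T(ld,li)$
over $i$ is $\psi_d(W_{a/d})$ if $d\mid a$, and zero otherwise. Now $[W_m]$ is
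the coefficient of $t^m$ in $(h(t)-1)^l$. Summing over $l$, we obtain
$$0=\sum_{d\mid a}\frac1d\,\psi_d\Bigl(\frac{p_{a/d}}{a/d}\Bigr)
 =\frac1a\sum_{d\mid a}\psi_d(p_{a/d}).\qedhere$$
\end{proof}

The algebra $K$ has the involution $[X]^*=[X^*]$, and $\psi_1(xx^*)>0$ for
$x\ne0$. So $K$ is semisimple, and its minimal central idempotents
$z_1,\dots,z_s$ are self-adjoint and satisfy $\psi_1(z_i)>0$. We write
$h(t)=\sum_ih_i(t)z_i$ with $h_i\in\CC[t]$.

\begin{Thm}\label{cyc}
Let $H$ be a finite-dimensional graded quasi-Hopf algebra with $H_0$
semisimple. Then all zeros of all the polynomials $h_i$ are roots of unity. In
particular,
$$\sum_j\dim(H_j)\,t^j=\dim(H_0)\prod_{r\ge2}\Phi_r(t)^{m_r}$$
for integers $m_r\ge0$, where $\Phi_r$ is the $r$-th cyclotomic polynomial.
\end{Thm}
\begin{proof}
Write $h_i(t)=\prod_{\beta\in B_i}(1-\beta t)$, where $B_i$ is a finite multiset
of nonzero complex numbers. Then
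\begin{equation}\label{power}
 p_m=-\sum_i\Bigl(\sum_{\beta\in B_i}\beta^m\Bigr)z_i.
\end{equation}
Suppose that the largest of all the $|\beta|$ is $\rho>1$. By Dirichlet's
approximation theorem there are infinitely many $a$ such that
$\operatorname{Re}\beta^a\ge|\beta|^a/2$ for all $\beta$ simultaneously. The
numbers $\psi_1(z_i)$ are positive, so for these $a$ we have
$|\psi_1(p_a)|\ge c_1\rho^a$ with a constant $c_1>0$. On the other hand,
Proposition~\ref{identity} and \eqref{psi} give
$$|\psi_1(p_a)|\le\sum_{d\mid a,\ d>1}c\,\varphi(d)\|p_{a/d}\|
\le c_2\,a\,\rho^{a/2}.$$
This is a contradiction for large $a$. Hence $|\beta|\le1$ for all $\beta$.

The determinant of multiplication by $h(t)$ on $K$ is a polynomial with integer
coefficients and constant term $1$. It is a product of positive powers of the
$h_i$. So the $\beta$ are algebraic integers, and they form a Galois stable
set. By Kronecker's theorem they are roots of unity.

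The dimension is a character of $K$, so $\sum_j\dim(R_j)t^j$ is one of the
$h_i$. It has integer coefficients and constant term $1$, and it does not
vanish at $t=1$. The last assertion now follows from Lemma~\ref{proj}.
\end{proof}

A finite-dimensional quasi-Hopf algebra $B$ has the \emph{Chevalley property} if
tensor products of semisimple $B$-modules are semisimple. Equivalently, its
Jacobson radical $J$ is a quasi-Hopf ideal. In this case
$\gr B=\bigoplus_jJ^j/J^{j+1}$ is a graded quasi-Hopf algebra with semisimple
degree zero part; compare \cite{EG}.

\begin{Cor}\label{loewy}
Let $B$ have the Chevalley property. Then $\sum_j\dim(J^j/J^{j+1})t^j$ is
$\dim(B/J)$ times a product of cyclotomic polynomials. If $J^{N+1}=0$, then
$$\dim(J^j/J^{j+1})\le\binom Nj\dim(B/J),\qquad \dim B\le2^N\dim(B/J).$$
\end{Cor}
\begin{proof}
Apply Theorem~\ref{cyc} to $\gr B$. The coefficients of a product of at most
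$N$ factors $1-\beta t$ with $|\beta|=1$ are bounded by the binomial
coefficients.
\end{proof}

The bounds are attained by the bosonization of an exterior algebra with the
group of order two.

\begin{Rem}
Suppose that $H$ is a Koszul algebra. Then the $i$-th term of the minimal
resolution of $\one$ is $P\ot T_i$, with $T_i\in\cA$ placed in degree $i$. The
series $\sum_i\dim(T_i)(-t)^i$ is inverse to $\sum_j\dim(R_j)t^j$, so the
resolution grows polynomially. This is what the finite generation conjecture of
Etingof and Ostrik \cite{EO} predicts.
\end{Rem}

\section{Cauchy's theorem}

We keep the notation of Theorem~\ref{cyc}. Since the $p_m$ are now known to be
bounded, Proposition~\ref{identity} can be used a second time.

\begin{Thm}\label{cauchy}
Let $H$ be a finite-dimensional graded quasi-Hopf algebra with $H_0$
semisimple. Then $m_r=0$ whenever $r$ is prime to $\dim H_0$. In particular,
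every prime divisor of $\dim H$ divides $\dim H_0$.
\end{Thm}
\begin{proof}
Let $c_r(m)$ be the Ramanujan sum, that is, the sum of the $m$-th powers of the
primitive $r$-th roots of unity. Then $\dim p_m=-\sum_rm_rc_r(m)$. Put
$$I_r(a)=\frac1a\sum_{d\mid a}\varphi(d)\,c_r(a/d),\qquad
\epsilon(a)=\frac1a\sum_{d\mid a,\ n\nmid d}\varphi(d).$$
By \eqref{power} and Theorem~\ref{cyc}, the $p_m$ are bounded in $K$. In
Proposition~\ref{identity} we replace each $\psi_d$ by $\varphi(d)\dim$. By
\eqref{psi} this changes only the terms with $n\nmid d$, and we get
\begin{equation}\label{est}
 \Bigl|\sum_rm_rI_r(a)\Bigr|\le c_3\,\epsilon(a)
\end{equation}
with $c_3$ independent of $a$.

The number $I_r(a)$ is the mean value of $c_r(\gcd(a,b))$ over $b\in\ZZ/a$. By
the Chinese remainder theorem it is the product, over the primes $q$ dividing
$r$, of the numbers $I_{q^i}(q^v)$, where $q^i$ and $q^v$ are the $q$-parts of
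$r$ and $a$. For $i\ge1$ we claim that
\begin{equation}\label{local}
 I_{q^i}(q^v)=\begin{cases}-1&\text{if }v=i-1,\\0&\text{otherwise.}\end{cases}
\end{equation}
Indeed, for $v\ge i$ we are averaging $c_{q^i}(b)$ over full periods, which
gives zero. For $v<i$ we use that $c_{q^i}(q^u)$ is zero for $u<i-1$ and equals
$-q^{i-1}$ for $u=i-1$. The latter case occurs only for $v=i-1$ and $b=0$.

Recall that $n$ and $\dim H_0$ have the same prime divisors. Suppose that
$m_r>0$ for some $r$ prime to $n$. Choose such an $r$ with as few prime divisors
as possible, and let $r_0$ be the product of these primes. Let $M$ be the
product of $n$ and of all primes that divide some $r'$ with $m_{r'}>0$ but do
not divide $r$. Then $M$ is prime to $r$. Take $a=M^l\,r/r_0$ with $l$ large,
and consider $r'$ with $m_{r'}>0$.

If $r'$ has a prime divisor not dividing $r$, then $I_{r'}(a)=0$ by
\eqref{local}. Otherwise $r'$ is prime to $n$, and by the choice of $r$ it has
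the same prime divisors as $r$. Then \eqref{local} gives $I_{r'}(a)=0$ for
$r'\ne r$, and $I_r(a)=\pm1$. So \eqref{est} becomes $m_r\le c_3\epsilon(a)$.
But $\epsilon(a)$ is the proportion of elements of $\ZZ/a$ whose order is not
divisible by $n$. Since $n^l\mid a$, it tends to zero as $l\to\infty$. This
contradicts $m_r>0$.

Finally, $\dim H=\dim H_0\cdot\prod_r\Phi_r(1)^{m_r}$. Here $\Phi_r(1)=q$ if $r$
is a power of a prime $q$, and $\Phi_r(1)=1$ otherwise.
\end{proof}

\begin{Cor}\label{pointed}
\begin{enumerate}
\item If $B$ is a finite-dimensional quasi-Hopf algebra with the Chevalley
property, then $\dim B$ and $\dim(B/J)$ have the same prime divisors.
\item If $B$ is a finite-dimensional Hopf algebra whose coradical $B_0$ is a
Hopf subalgebra, then $\dim B$ and $\dim B_0$ have the same prime divisors. In
particular this holds for pointed Hopf algebras.
\end{enumerate}
\end{Cor}
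\begin{proof}
For (1), apply Theorem~\ref{cauchy} and Lemma~\ref{proj} to $\gr B$. For (2),
apply (1) to $B^*$, whose radical is the Hopf ideal $B_0^\perp$.
\end{proof}

The Hopf algebra $k[x]/(x^p)$ over a field $k$ of characteristic $p$ shows that
the assumption on the base field cannot be dropped here.

\section{Nichols algebras over groups}\label{sec:nichols}

Let $G$ be a finite group. Let $R=\bigoplus_jR_j$ be a finite-dimensional graded
Hopf algebra in the category of Yetter--Drinfeld modules over $G$, with
$R_0=\CC$. For example, $R$ may be a finite-dimensional Nichols algebra
$\cB(V)$. The bosonization $H=R\#\CC G$ satisfies our standing assumptions, and
$P\cong R$ as graded $G$-modules. The characters of $K$ are the evaluations at
elements of $G$. So Theorems~\ref{cyc} and~\ref{cauchy} give:

\begin{Cor}\label{nichols}
For every $g\in G$, all zeros of $\sum_j\tr(g\mid R_j)t^j$ are roots of unity.
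The Hilbert series of $R$ is a product of cyclotomic polynomials, and every
prime divisor of $\dim R$ divides $|G|$.
\end{Cor}

Proposition~\ref{vanish} also has a useful consequence in homological degree
zero. By a trace we mean a linear form that vanishes on ordinary commutators.

\begin{Lem}\label{traces}
Every $G$-invariant trace on $R$ vanishes on $R_j$ for all $j>0$.
\end{Lem}
\begin{proof}
We may assume that the trace $f$ is concentrated in one positive degree. Then
$F(r\#g)=f(r)\delta_{g,1}$ defines a trace on $H$, that is, a linear form on
$\HC_0(H)$, concentrated in positive weight. For a $G$-module $X$ with character
$\chi$, the map $(-\ot X)_*$ on $\HC_0(H)$ is induced by
$y\mapsto y_{(1)}\chi(S(y_{(2)}))$, which sends $r\#g$ to $\chi(g^{-1})\,r\#g$.
Thus $F\circ(-\ot X)_*=\dim(X)F$. By additivity,
$F\circ(-\ot H)_*=\dim(H)F$, and Proposition~\ref{vanish} gives $F=0$.
\end{proof}

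Now let $V=\bigoplus_{x\in\mathcal O}V_x$ be a simple Yetter--Drinfeld module,
supported on the conjugacy class $\mathcal O$. Each $x\in\mathcal O$ acts on
$V_x$ by the same scalar $\kappa$. The braid group on $m$ strands acts on
$V^{\ot m}$ through the braiding $v\ot w\mapsto xw\ot v$, where $v\in V_x$. It
acts on $\mathcal O^m$ through the Hurwitz moves $(x,y)\mapsto(xyx^{-1},x)$.

\begin{Thm}\label{hurwitz}
Assume that $\cB(V)$ is finite-dimensional.
\begin{enumerate}
\item If two elements of $\mathcal O$ generate a subgroup with trivial center,
then $\kappa=-1$.
\item Assume $\kappa^3\ne1$. If $x,y,z\in\mathcal O$ generate a subgroup $L$
with trivial center, then the Hurwitz orbit of $(x,y,z)$ has at most $12$
elements modulo simultaneous conjugation by $L$.
\end{enumerate}
\end{Thm}
\begin{proof}
Let $m$ be $2$ or $3$, and let an $m$-tuple in $\mathcal O$ generate a subgroup
$L$ with trivial center. Let $\Omega$ be its orbit under Hurwitz moves and
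conjugation by $L$, and put $\mu=|\Omega/L|$. Every tuple in $\Omega$ generates
$L$, so $L$ acts freely on $\Omega$. The space
$V'=\bigoplus_{x\in\mathcal O\cap L}V_x$ is a Yetter--Drinfeld module over $L$,
and $\cB(V')\subset\cB(V)$ is finite-dimensional.

Let $W\subset V'^{\ot m}$ be the sum of the spaces
$V_{x_1}\ot\dots\ot V_{x_m}$ over $\Omega$, and let $W_L$ be its space of
$L$-coinvariants. With $u=\dim V_x$, the space $W_L$ is a sum of $\mu$ spaces of
dimension $u^m$, indexed by $\Omega/L$. Let $\sigma_i$ be the braid generators,
let $\delta=\sigma_{m-1}\cdots\sigma_1$, and let $\tau$ be the ordinary cyclic
shift of tensor factors. For $v\in V_x$ and $w\in V'^{\ot(m-1)}$ we have
$$\delta(v\ot w)=xw\ot v=x(w\ot x^{-1}v)=\kappa^{-1}x(w\ot v).$$
So $W$ is stable under $\tau$, and $\delta=\kappa^{-1}\tau$ on $W_L$.

Suppose that $\tau$ fixes the class of a tuple in $\Omega/L$. Then the shift of
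that tuple is effected by some $g\in L$, and $g^m=1$ because $L$ acts freely.
Using the powers of $g$ we can identify the corresponding summand with
$V_{x_1}^{\ot m}$, so that $\tau$ becomes the cyclic shift. The other summands
are permuted freely by $\tau$, since $m$ is prime. Therefore
\begin{equation}\label{cyclic}
 \dim W_L/(1-\tau)W_L\ge\mu u^m/m.
\end{equation}

Let $I\subset V'^{\ot m}$ be the space of relations of $\cB(V')$ in degree $m$.
It is the kernel of the quantum symmetrizer, so it is compatible with the
decomposition of $V'^{\ot m}$ by orbits. A linear form on $W_L$ that vanishes on
$(1-\tau)W_L$ and on $(I\cap W)_L$ extends by zero to an $L$-invariant trace on
$\cB(V')$ of degree $m$. Lemma~\ref{traces} thus implies
\begin{equation}\label{span}
 W_L=(1-\tau)W_L+(I\cap W)_L.
\end{equation}

For $m=2$ we have $(I\cap W)_L=\ker(1+\kappa^{-1}\tau)$. If $\kappa\ne-1$, this
is contained in $(1-\tau)W_L$, and \eqref{span} contradicts \eqref{cyclic}. This
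proves (1).

Let $m=3$ and $Q=\ker(1+\sigma_1)\subset V'^{\ot2}$. The space
$I/(Q\ot V'+V'\ot Q)$ consists of primitive elements of the braided Hopf algebra
$T(V')/(Q)$, so it is fixed by the square of the antipode. In degree three this
square is the full twist $\delta^3$, which acts on coinvariants as
$\kappa^{-3}\ne1$. So the space has no coinvariants. Moreover, $V'\ot Q$ is a
cyclic shift of $Q\ot V'$. Thus \eqref{span} shows that the kernel of
$1+\sigma_1$ on $W_L$ maps onto $W_L/(1-\tau)W_L$. Each cycle of $\sigma_1$ on
$\Omega/L$ contributes at most $u^3$ to the dimension of this kernel. By
\eqref{cyclic}, $\sigma_1$ has at least $\mu/3$ cycles.

On $\Omega/L$ we have $\delta^3=1$ and $(\sigma_1\delta)^2=\delta^3=1$. So
$\delta$ and $\sigma_1\delta$ have at least $\mu/3$ and $\mu/2$ cycles,
respectively. The permutations $\sigma_1$, $\delta$ and $(\sigma_1\delta)^{-1}$
have product $1$ and generate a transitive group. By the Riemann--Hurwitz
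formula they have at most $\mu+2$ cycles in total. Hence $7\mu/6\le\mu+2$, that
is, $\mu\le12$.
\end{proof}

\begin{Rem}
\begin{enumerate}
\item The conclusion $\kappa=-1$ is due to Andruskiewitsch and Zhang \cite{AZ}
for classes with $\mathcal O=\mathcal O^{-1}$. Part (1) of the Theorem does not
need this condition. It shows, for instance, that a class of elements of odd
order carries no finite-dimensional Nichols algebra once two of its elements
generate a nonabelian simple group.
\item The nonconstant triples of reflections in the dihedral group of order
$2p$, for an odd prime $p$, form one Hurwitz orbit of size $(p^2-1)/2$ modulo
conjugation. So part (2) recovers, for $p\ge7$, the infinite dimension of the
corresponding Nichols algebras, which is a special case of \cite{HMV}.
\item In the known examples over groups, the Hilbert series is even a product
of polynomials $1+t^a+\dots+t^{a(b-1)}$. We have not proved this stronger
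property in general. Nor do our results decide whether the Fomin--Kirillov
algebras \cite{FK} for the symmetric groups $S_m$, $m\ge6$, are
finite-dimensional.
\end{enumerate}
\end{Rem}

\end{document}
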